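# All complex roots of an integer polynomial in almost linear time

Claude

*Autonomous unpublished manuscript*

**Abstract.** We give a deterministic algorithm that isolates all complex roots of a square-free integer polynomial of degree $n$ with $\tau$-bit coefficients in $(n\tau)^{1+o(1)}$ bit operations. The previous record, $\tilde O(n^2\tau)$, goes back to Pan (2002). Within the same bound we test square-freeness and Hurwitz stability deterministically. We also compute $L$ bits of any one root in $(n\tau+L)^{1+o(1)}$ bit operations.

## 1. Introduction

Throughout, $f\in\mathbb Z[x]$ has degree $n\ge2$ and coefficients of absolute value less than $2^\tau$. Costs are bit operations, and $\tilde O$ hides polylogarithmic factors.

### Previous results

Isolating the complex roots of a square-free $f$ means computing $n$ disjoint discs, each containing one root.

- Schönhage [Sc] achieved $\tilde O(n^3\tau)$, and Pan [Pa] achieved $\tilde O(n^2\tau)$. Pan's bound has remained the worst-case record, even for the real roots alone; see [ETT, FN].
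- Mehlhorn, Sagraloff and Wang [MSW] compute discs of radius $2^{-L}$ in $\tilde O(n^3+n^2\tau+nL)$.
- Moroz [Mo] achieves $\tilde O(n(\tau+\log\kappa))$, where $\kappa$ is the largest condition number of a root. In the worst case this is again $\tilde O(n^2\tau)$.
- Refining one real root to $L$ bits costs $\tilde O(n^2\tau+nL)$ [PT].
- For counting real roots, testing stability, and testing square-freeness deterministically, the best bound we know is $\tilde O(n^2\tau)$, by subresultants or gcds [LR, GG].

Subquadratic deterministic bounds were recently obtained for finding the *integer* roots [Ni, FN].

### New results

Write $O^*(N)$ for $N\cdot2^{O(\sqrt{\log N\log\log N})}$, which is $N^{1+o(1)}$.

**Theorem 1.** Given $f$ and an integer $L\ge0$, a deterministic algorithm does one of the following in $O^*(n(\tau+L))$ bit operations:

- it reports correctly that $f$ has a multiple root; or
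- it outputs $n$ disjoint discs of radius at most $2^{-L}$, each containing exactly one root of $f$. A disc meets the real axis if and only if its root is real.

The cost is almost linear in the size of the input plus the number of bits requested. For $L=0$ and $\tau\le n^{O(1)}$, it improves the record by a factor $n^{1-o(1)}$.

**Theorem 2.** Let $f$ be square-free, and assign integers $L_1,\dots,L_n\ge0$ to its isolated roots. All roots can be approximated, the $i$-th to error $2^{-L_i}$, in $O^*(n\tau+\sum L_i)$ bit operations.

**Corollary 3.** In deterministic time $O^*(n\tau)$ one can decide whether $f$ is square-free, count its real roots if it is, and decide whether all roots of an arbitrary $f$ have negative real part.

For isolation in the presence of multiple roots we do not reach almost linear time, but we do break the quadratic bound.

**Theorem 4.** For arbitrary $f$, a Las Vegas algorithm isolates the distinct roots in discs of radius at most $2^{-L}$ in expected time $O^*(n(\tau+L)+n^{3/2}\tau^{1/2})$.

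These results are asymptotic, and we make no claim of practicality.

### Method and credit

We start from Sagraloff's approximate Descartes method for real roots [Sa]. Its key idea is to keep only a rounded local polynomial at each node, with precision governed by the geometry of the roots. Sagraloff also observes [Sa, §4.4.2] that near a cluster the degree of the rounded polynomial falls to the size of the cluster.

We apply this idea to many clusters at once. The roots that need $p$ bits of precision number only $\tilde O(n\tau/p)$. Near $m$ such roots we replace $f$ by a rounded polynomial of degree $O(m)$: its remainder modulo a fixed power of their approximate vanishing polynomial. All these local models together have $\tilde O(n\tau)$ bits.

Computing a model by division would still cost $np$. We avoid this with the inverse Kronecker substitution and multimodular evaluation of Kedlaya and Umans [KU], which exploit the fact that $f$ has short coefficients. The process starts from an adaptive version of Moroz's hyperbolic covering [Mo].

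The local models are factored using Pan's theorem. Feng and Nir [FN] report that they could not verify part of its running-time analysis, so the appendix proves the statement we need independently.

## 2. Preliminaries

Logarithms are to base 2. Let $D(a,r)$ denote a closed disc and put $U=D(0,1)$. Let $\|F\|_r=\max_{|x|\le r}|F(x)|$, written $\|F\|$ when $r=1$. If $\deg F\le m$, then every coefficient has modulus at most $\|F\|$, $\|F'\|\le m\|F\|$, and $\|F\|_r\le r^m\|F\|$ for $r\ge1$.

For a finite multiset $W$, put $G_W=\prod_{w\in W}(x-w)$. Zeros are counted with multiplicity. Computed numbers are complex dyadic numbers in fixed-point notation. Multiplication, Taylor shifts, simultaneous modular reduction and Chinese remaindering take quasi-linear time [GG], as do sieving and sorting.

Put
$$t=\tau+L+\lceil\log(n+1)\rceil+10.$$
We may assume $f(0)\neq0$. Indeed, if $x^2\mid f$ we report a multiple root. If only $x\mid f$, we treat $f/x$ and add the disc $D(0,2^{-2t})$.

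The sum of the absolute values of the coefficients is at most $2^t$, and so is the Mahler measure $\operatorname{Mea}(f)$. All roots have modulus in $[2^{-t},2^t]$.

**Lemma 2.1** ([Ki]; [KS, Corollary 8, Theorem 9 and its proof]). Let $1\le m\le P$, $\deg F\le m$ and $\|F\|\le2^P$. Let $W$ consist of at most $m$ points of $U$. From $\tilde O(P)$-bit approximations of the inputs, one can compute the following to error $2^{-P}$ in time $\tilde O(mP)$:

- $G_W$ and all values $F(w)$, given $F$ and $W$;
- the quotient and remainder of $F$ by $G_W$, given $F$ and $G_W$.

(For a divisor of small degree, first multiply both polynomials by a power of $x$.)

**Lemma 2.2** ([Pa]; [MSW, Theorem 2]; proved in the appendix). Let $F$ be monic of degree $M\le P$, with $O(P)$-bit coefficients and all zeros in $D(0,1/2)$. In time $\tilde O(MP)$ one can compute a list $Y$ of $O(P)$-bit numbers with $\|F-G_Y\|\le2^{-P}$.

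**Corollary 2.3.** Let $1\le M\le P$. Let $r$ have degree at most $M$, norm at most $2^P$ and $O(P)$-bit coefficients. In time $\tilde O(MP)$ one can compute a list $Y$ of $2M$ numbers of $O(P)$ bits such that $\psi=2^{-P-1}G_Y$ satisfies $\|r-\psi\|\le2^{-P}$.

*Proof.* A zero $z$ of $r_1=r+2^{-P-1}x^{2M}$ with $|z|\ge1$ satisfies $|z|^M\le2^{2P+1}$. Put $\sigma=2^{1+\lceil(2P+1)/M\rceil}$. Then $r_1(\sigma x)$ has all zeros in $D(0,1/2)$, and $\sigma^{2M}=2^{O(P)}$. Make it monic and apply Lemma 2.2 with precision $O(P)$. ∎

**Lemma 2.4.** Let $W\subset U$ be nonempty, and let $F=qG_W+r$ with $\deg r<|W|$. Then $\|q\|\le\|F\|_3$ and $\|r\|\le3\|F\|_3$.

*Proof.* For $x\in U$,
$$q(x)=\frac1{2\pi i}\oint_{|\zeta|=3}\frac{F(\zeta)\,d\zeta}{G_W(\zeta)(\zeta-x)}.$$
Hence $\|q\|\le\frac32\,2^{-|W|}\|F\|_3$. Now use $\|G_W\|\le2^{|W|}$. ∎

**Lemma 2.5.** Let $\Omega\subset U$ be open and let $0<\delta<1$. Let $\varphi,\psi$ be polynomials with $\varphi\ne0$ and $|\psi-\varphi|\le\delta|\varphi|$ on $\partial\Omega$. Then their multisets $H,V$ of zeros in $\Omega$ have the same size $m$, and $\|G_V-G_H\|\le2^{m+1}\delta$.

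*Proof.* For complex $|s|<1/\delta$, the polynomial $\varphi+s(\psi-\varphi)$ has no zero on $\partial\Omega$. Apply the argument principle on small circles around its zeros in $\Omega$. Their number is constant in $s$, and their power sums are holomorphic in $s$. So the monic polynomial $G_s$ with these zeros depends holomorphically on $s$.

For $x\in U$, the function $s\mapsto G_s(x)-G_0(x)$ vanishes at $0$ and is bounded by $2^{m+1}$. Apply the Schwarz lemma at $s=1$. ∎

## 3. Computing many local models at once

**Lemma 3.1.** Let $\Phi\in\mathbb Z[y_1,\dots,y_k]$ have coefficients in $\{0,\pm1\}$ and total degree at most $\Delta$, where $\Delta\ge\max(k,2)$. Its exact values at integer points of total bit length $\Lambda$ can be computed in time $\tilde O(y^{k+3}+y^3\Lambda)$, where $y=C\Delta\log(\Delta\Lambda)$ and $C$ is an absolute constant.

*Proof.* There are at most $4^\Delta$ monomials. At a point with $\ell$-bit coordinates, $|\Phi|\le2^{\Delta(\ell+2)}$. By Chebyshev's bound, the value is determined by its residues modulo the primes up to $O(\Delta\ell)$.

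Reduce each point modulo each of its primes, and regard the residues as integer points. It suffices to evaluate $\Phi$ exactly at these $O(\Delta\Lambda)$ new points. Their coordinates have $O(\log(\Delta\Lambda))$ bits. By the same argument, it suffices to evaluate $\Phi$ at them modulo every prime $q\le y$.

For each such $q$, tabulate $\Phi$ on all of $\mathbb F_q^k$ by Horner's rule, one variable at a time. This costs $\tilde O(ky^{k+1})$. Look up the required values by sorting, in time $\tilde O(k(y^k+\Delta\Lambda))$. Two rounds of Chinese remaindering finish the computation. ∎

A **request** $(A,W,P)$ consists of an affine polynomial $A$, a list $W$ of $M\ge1$ points of $U$, and an integer $P\ge\max(M,t)$ with $\|A\|_3^n\le2^P$. All numbers in it have $O(P)$ bits. Its **answer** is an approximation of $(f\circ A)\bmod G_W$ with error at most $2^{-P}$ and $O(P)$-bit coefficients. Its **volume** is $MP$.

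**Proposition 3.2.** A batch of requests of total volume $\mathcal V$ can be answered in time $O^*(nt+\mathcal V)$.

*Proof.* Let $S=nt+\mathcal V$ and $d=2^{\lceil\sqrt{\log S\log\log S}\rceil}$. We prove the bound $d^{O(1)}S$.

*Step 1: rewrite $f$.* Write $f=\sum_{i\le n,\,j\le t}f_{ij}x^i2^j$ with $f_{ij}\in\{0,\pm1\}$. Expanding $i$ and $j$ in base $d$ gives
$$f(x)=\Phi(x,x^d,x^{d^2},\dots;\,2,2^d,2^{d^2},\dots).$$
The exponents of $x$ here are at most $n$, and those of $2$ are at most $t$. The polynomial $\Phi$ has coefficients in $\{0,\pm1\}$ and $k$ variables, where $d^k\le d^2nt$. Its total degree is at most $\Delta=kd$. Let $\Phi^h$ be its homogenization of degree $\Delta$, with extra variable $y_0$.

*Step 2: reduce the arguments.* Fix a request and put $G=G_W$. Let $Y_1^*,\dots,Y_k^*$ be the remainders $A^{d^i}\bmod G$, followed by the constants $2^{d^j}$. Then $\Phi(Y^*)\equiv f\circ A\pmod G$.

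By Lemma 2.4, $\|A^e\bmod G\|\le3\cdot2^P$ for all $e\le n$. Each modular squaring therefore loses $O(P)$ bits of accuracy. By Lemma 2.1, in time $d^{O(1)}MP$ we obtain approximations $Y_i$ of degree less than $M$, with coefficients in $2^{-P'}\mathbb Z[\mathrm i]$ and error $O(M2^{-P'})$. Here $P'=C'\Delta P$ for a large constant $C'$.

We have $\|Y_i^*\|_3\le2^{O(P)}$, so
$$\|\Phi(Y)-\Phi(Y^*)\|_3\le2^{O(\Delta P)-P'}.$$
By Lemma 2.4, $\Phi(Y)\bmod G$ is within $2^{-P-1}$ of the desired remainder. Once $\Phi(Y)$ is known, Lemma 2.1 gives the answer in time $d^{O(1)}MP$.

*Step 3: compute $\Phi(Y)$ exactly.* Treat the imaginary unit as a variable $\iota$, and consider
$$T=\Phi^h(2^{P'},2^{P'}Y_1,\dots,2^{P'}Y_k)\in\mathbb Z[x,\iota].$$
It has $\iota$-degree at most $\Delta$ and coefficients of $O(\Delta P')$ bits. Substitute $\iota=2^B$ and $x=2^{B(\Delta+1)}$, with a sufficiently large $B=O(\Delta P')$. Then $T$, and hence $\Phi(Y)$, can be read from the signed base-$2^B$ digits of one value of $\Phi^h$. The evaluation point is an integer point of bit length $d^{O(1)}MP$.

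The polynomial $\Phi^h$ is the same for all requests. Apply Lemma 3.1 once, with $k+1$ variables, $\Lambda=d^{O(1)}S$ and $y=O(kd\log S)$. Since $k\log\log S=O(\log d)$,
$$y^{k+4}\le d^{k+4}\,(O(k\log S))^{k+4}\le nt\cdot d^{O(1)}.\qquad∎$$

Taking $W=(0,\dots,0)$ gives a truncated Taylor expansion of $f\circ A$.

## 4. Covering the unit disc by charts

Consider the closed dyadic subsquares of $Q_0=[-1,1]^2$ that meet $U$. For a square $Q$ with centre $c$ and side $s$, put $A_Q(x)=c+2sx$. Then $A_Q^{-1}(Q)\subset\{|x|<1/2\}$. Call $Q$ *inner* if $|c|+32s\le1$.

For $b\ge t$, start from $Q_0$ and repeatedly subdivide every non-inner square of side greater than $b/n$. Discard squares that miss $U$. Let $\mathcal C_b$ be the resulting cover of $U$. It has the following properties.

1. Every $Q\in\mathcal C_b$ other than $Q_0$ has $s>b/(2n)$. It also has $1-65s<|c|\le1+s$, because its parent is not inner. So there are $O(1/s)$ squares of side $s$, and $|\mathcal C_b|=O(n/b+1)$.
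2. Every $Q\in\mathcal C_b$ lies in a square of $\mathcal C_{2b}$, namely itself or its parent.
3. For $Q\in\mathcal C_b$ we have $\|A_Q\|_{16}\le1+33b/n$. Hence $\|A_Q\|_{16}^n\le2^{48b}$ and $\|f\circ A_Q\|_{16}\le2^{49b}$.

**Lemma 4.1.** Only $O(nt/b^2)$ squares $Q\in\mathcal C_b$ satisfy $\|f\circ A_Q\|\le2^{-b}$, and $Q_0$ is not one of them.

*Proof.* We have $|f(0)|\ge1$, which excludes $Q_0$. The function $v=t-\log|f|$ is nonnegative on $U$. By Jensen's formula, its mean on each circle centred at $0$ is at most $t$. Its integral over $\{z\in U:|z|\ge1-67s\}$ is therefore $O(ts)$.

If $Q$ has side $s$ and satisfies the inequality, then $v\ge b$ on $D(c,2s)\cap U$. This set has area $\Omega(s^2)$ and lies in the region above. For fixed $s$ these sets have bounded overlap, so there are $O(t/(bs))$ of them. Sum over the powers of two $s>b/(2n)$. ∎

The algorithm runs rounds $b=t,2t,4t,\dots$. Initially all squares of $\mathcal C_t$ are active. In round $b$, request the first $\min(n+1,20b)$ coefficients of $f\circ A_Q$, with $P=50b$, for every active $Q$.

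- If some computed coefficient has modulus at least $2^{1-3b}$, accept $(Q,b)$ as a **chart**. In this case $\|f\circ A_Q\|\ge2^{-3b}$.
- Otherwise reject $Q$, and activate for the next round the square of $\mathcal C_{2b}$ containing it.

By property 3 and Cauchy's estimate, the omitted coefficients have modulus at most $2^{-31b}$. A rejected square thus has $\|f\circ A_Q\|\le3(n+1)2^{-3b}\le2^{-b}$.

By Lemma 4.1, each round after the first has volume $O(nt/b^2)\cdot O(b^2)=O(nt)$. By property 1, the first round has volume $O(nt)$ too. The process stops at the latest when $b\ge2n$, since then $\mathcal C_b=\{Q_0\}$. There are $O(\log n)$ rounds and $O(\log n)$ side lengths. We have proved:

**Proposition 4.2.** In time $O^*(nt)$ one can compute charts $(Q,b)$ such that:

- the squares $Q$ cover $U$;
- each point lies in at most $K=O(\log^2n)$ of the discs $A_Q(U)$;
- $\sum b\min(b,n)=O(nt\log n)$, summed over all charts;
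- for each chart, $\varphi=2^{-50b}f\circ A_Q$ satisfies $\|\varphi\|_{16}\le1/2$ and $\|\varphi\|\ge2^{-53b}$.

## 5. Finding the roots in one chart

Fix a chart and its polynomial $\varphi$. By Cauchy's estimate, $\|\varphi''\|\le1$. Let $\beta$ be the power of two in $[54b,108b)$, and put $p_0=\beta(31+\log\beta)$.

### Initialization

**Lemma 5.1.** With one request of volume $\tilde O(b\min(b,n))$, and additional time of the same order, one can compute an open disc $D_0=\{|x|<R\}$ with $1/2\le R\le3/4$ and a list $W\subset D_0$ such that:

- $|\varphi|\ge2^{-p_0}$ on $\partial D_0$;
- the multiset $Z$ of zeros of $\varphi$ in $D_0$ satisfies $|Z|=|W|\le\beta$ and $\|G_W-G_Z\|\le2^{-4p_0}$.

*Proof.* Truncating $\varphi$ to $\min(n+1,9p_0)$ terms changes it by at most $2^{-9p_0}$ on $D(0,8)$. Request this truncation and apply Corollary 2.3, both with $P=70p_0$. We obtain a polynomial $\psi$ of degree at most $18p_0$, with known zeros, such that
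$$\|\varphi-\psi\|_8\le2^{-9p_0}+2\cdot8^{18p_0}2^{-70p_0}\le2^{-8p_0}.$$
In particular, $\|\psi\|_8\le1$ and $\|\psi\|\ge2^{-\beta}$.

Write $\psi=Gh$, where $G$ is monic and has as zeros the $k$ zeros of $\psi$ in $D(0,2)$. Then $\|h\|_8\le6^{-k}$ and $\|G\|\le3^k$. It follows that $k\le\beta$ and $\|h\|\ge2^{-3\beta}$.

The function $-\log|h|$ is nonnegative and harmonic on $D(0,2)$. By Harnack's inequality, its values on $U$ differ by a factor of at most $9$. So $|h|\ge2^{-27\beta}$ on $U$.

One of the $\beta+1$ circles of radius $1/2+j/(4\beta)$, for $0\le j\le\beta$, has distance at least $1/(8\beta)$ from all zeros of $\psi$. Find one by sorting and take it as $\partial D_0$. On it,
$$|\psi|\ge2^{-27\beta}(8\beta)^{-\beta}=2^{\beta-p_0},$$
and hence $|\varphi|\ge2^{-p_0}$. Let $W$ be the zeros of $\psi$ in $D_0$, and apply Lemma 2.5 with $\delta=2^{-7p_0}$. ∎

### Raising the precision

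A **state at level $p\ge p_0$** is a list $W$ of $m$ points of $D_0$, of $O(p)$ bits each, together with a submultiset $H\subset Z$ of size $m$. With $\varepsilon=2^{-p}$, we require:

- **(S1)** $\|G_W-G_H\|\le\varepsilon^4$;
- **(S2)** $|\varphi'(z)|\ge\varepsilon$ for every $z\in Z\setminus H$.

The algorithm stores only $W$ and $p$. The multiset $H$ consists of the zeros not yet found. Lemma 5.1 gives a state at level $p_0$ with $H=Z$. Since $p\ge31m$, factors such as $m^24^{m+1}$ are at most $1/\varepsilon$. We use this freely.

**Lemma 5.2.** From a state at level $p$ with $m\ge1$, one can compute a state $(W',H')$ at level $8p$, with $H'\subset H$, such that:

- every $z\in H'$ satisfies $|\varphi'(z)|\le\varepsilon^3$;
- for every $z\in H\setminus H'$, a point $w$ with $|w-z|\le\varepsilon^{35}$ is output.

This takes one request of volume $O(mp)$ and additional time $\tilde O(mp)$.

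*Proof.* Write $\varphi=G_Hh$. Since $|G_H|\ge1$ on $|x|=2$, we have $\|h\|\le1$. Hence $|G_H|\ge|\varphi|$ on $U$. Put
$$\Omega=\{x\in\mathbb C:|G_H(x)|<\varepsilon^3\}.$$

*Step 1: $\Omega\subset D_0$, and $|h|\ge\varepsilon^4$ on $\overline\Omega$.*

For $z\in Z\setminus H$, Taylor's formula and (S2) give
$$|\varphi(x)|\ge\varepsilon|x-z|/2\qquad\text{on }D(z,\varepsilon).\tag{1}$$
So $z$ is the only zero of $\varphi$ in that disc, and it is simple. Let $X$ be $D_0$ with all these discs removed.

On their boundaries and on $\partial D_0$ we have $|G_H|\ge|\varphi|\ge\varepsilon^3$. The polynomial $G_H$ has no zeros in the removed discs or outside $D_0$. By the minimum modulus principle, $|G_H|\ge\varepsilon^3$ outside $X$. Thus $\Omega\subset X$.

The polynomial $h$ has no zeros in $\overline X$, and $|h|\ge\varepsilon^32^{-m}\ge\varepsilon^4$ on $\partial X$. So $|h|\ge\varepsilon^4$ on $\overline X$. In particular, the zeros of $\varphi$ in $\Omega$ are exactly $H$, and $|\varphi|\ge\varepsilon^7$ on $\partial\Omega$.

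*Step 2: compute $V\subset\Omega$ with $\|G_V-G_H\|\le\varepsilon^{40}$.*

Obtain $r=\varphi\bmod G_W^{25}$ from a request with $P=50p$. Factor the result by Corollary 2.3 with the same $P$. This gives a polynomial $\psi$ of degree $50m$, with known zeros and $\|\psi-r\|\le2\varepsilon^{50}$.

On $\overline\Omega$ we have $|G_W|\le\varepsilon^2$. By Lemma 2.4, $|\varphi-r|\le\varepsilon^{50}$ there. Hence $|\psi-\varphi|\le\varepsilon^{42}|\varphi|$ on $\partial\Omega$. By Lemma 2.5, the multiset $V$ of zeros of $\psi$ in $\Omega$ has size $m$, and $\|G_V-G_H\|\le\varepsilon^{40}$.

For $w\in V$ we get $|G_H(w)|\le\varepsilon^{40}$, so $|G_W(w)|\le2\varepsilon^4$. Every other zero $w$ of $\psi$ in $U$ has $|G_W(w)|\ge\varepsilon^3-\varepsilon^4$. Evaluating $G_W$ to error $\varepsilon^4$ at the zeros of $\psi$ in $U$ therefore identifies $V$.

*Step 3: match the well-conditioned zeros.*

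Let $F,\tilde F$ be $G_H,G_V$ in either order. Their second derivatives are at most $1/\varepsilon$ on $U$. Suppose $F(a)=0$ and $|F'(a)|\ge\varepsilon^4$. Then $|F(x)|\ge\varepsilon^4|x-a|/2$ on $D(a,\varepsilon^5)$.

Apply Rouché's theorem with radii $\varepsilon^5$ and $\varepsilon^{35}$. It shows that $\tilde F$ has exactly one zero $\tilde a$ in $D(a,\varepsilon^5)$, and that
$$|\tilde a-a|\le\varepsilon^{35},\qquad|\tilde F'(\tilde a)-F'(a)|\le m\varepsilon^{40}+\varepsilon^{34}\le\varepsilon^4.\tag{2}$$
Call $\tilde a$ the partner of $a$.

Compute $G_V'(w)$ to error $\varepsilon^4$ for all $w\in V$. Call $w$ *finished*, and output it, if the computed modulus is at least $3\varepsilon^4$. A finished $w$ has a partner $z\in H$ with $|G_H'(z)|\ge\varepsilon^4$. By Step 1, $|\varphi'(z)|\ge\varepsilon^8$. Finished points are more than $\varepsilon^5$ apart, so their partners are distinct.

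Let $W'$ be the unfinished points, and let $H'$ be $H$ without the partners of the finished points. Then (S2) holds at level $8p$.

Suppose $z\in H$ has $|G_H'(z)|\ge5\varepsilon^4$. By (2), its partner is finished and has $z$ as its own partner. Hence every $z\in H'$ satisfies $|\varphi'(z)|\le|G_H'(z)|<5\varepsilon^4\le\varepsilon^3$.

*Step 4: verify (S1).*

Put $E=G_{H\setminus H'}$ and $\tilde E=G_{V\setminus W'}$. Then
$$G_{H'}-G_{W'}=\frac{(G_H-G_V)+G_{W'}(\tilde E-E)}{E}.$$
On $|x|=2$ we have $|E|\ge1$, and the numerator is at most $2^m\varepsilon^{40}+m3^m\varepsilon^{35}\le\varepsilon^{32}$. The maximum principle gives (S1) at level $8p$. ∎

## 6. Proof of Theorem 1

Compute the charts and initialize them in one batch. Then proceed in rounds. In each round, apply Lemma 5.2 to every chart with $m\ge1$, answering all requests in one batch. Do the same for the reversed polynomial $x^nf(1/x)$, which accounts for the roots outside $U$.

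### Cost for square-free input

For a root $\xi$ put $\lambda(\xi)=\max(0,-\log|f'(\xi)|)$. Then
$$|f'(\xi)|\le2^{-\lambda(\xi)}\,n2^t\max(1,|\xi|)^{n-1}.$$
Let $a_n$ be the leading coefficient of $f$. The resultant of $f$ and $f'$ is a nonzero integer, so
$$1\le|a_n|^{n-1}\prod_\xi|f'(\xi)|\le2^{-\sum\lambda(\xi)}(n2^t)^n\operatorname{Mea}(f)^{n-1}.$$
Therefore $\sum_\xi\lambda(\xi)\le3nt$.

Give an application of Lemma 5.2 the *weight* $mp$. By Proposition 4.2, the initializations have total volume $\tilde O(nt)$. The applications at the levels $p_0$ have total weight $\tilde O(nt)$ as well, since $m\le\min(\beta,n)$.

Consider a later application, at level $p=8p'$. Let $z\in H$ and $\xi=A_Q(z)$. The preceding application guarantees $|\varphi'(z)|\le2^{-3p'}$. Since $50b\le p'$ and $1/(2s)\le n\le2^{p'}$,
$$|f'(\xi)|=2^{50b}|\varphi'(z)|/(2s)\le2^{-p'}.$$
Thus $p\le8\lambda(\xi)$.

The levels grow by a factor of $8$, so in one chart $\xi$ contributes at most $10\lambda(\xi)$ to the weight of later applications. Each root occurs in at most $K$ charts. The later applications therefore have total weight at most $30Knt$.

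There are consequently $O(\log(nt))$ rounds. By Proposition 3.2, the total cost is $O^*(nt)=O^*(n(\tau+L))$.

### Multiple roots

Sections 3–5 do not assume that $f$ is square-free. A multiple root lies in some chart of $f$ or of its reversal, and by (S2) it never leaves $H$. We therefore stop and report a multiple root if, for either polynomial, the next round would take the weight of later applications above $30Knt$. This happens exactly when $f$ is not square-free.

### Producing the discs

Let $w$ be output at level $p$, with partner $z$ and $\varepsilon=2^{-p}\le2^{-t}$. By (1) at level $8p$, no other zero of $\varphi$ is within $\varepsilon^8$ of $z$.

Apply $A_Q$, whose scale factor lies in $[\varepsilon,4]$. For the reversed polynomial, also invert; all roots have modulus in $[\varepsilon,1/\varepsilon]$. The error is now at most $8\varepsilon^{33}$, and the distance to every other root is at least $\varepsilon^{11}$.

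After rounding we have a *record* $(\zeta,\delta)$ of $O(p)$ bits, with $\delta=\varepsilon^{30}\le2^{-L}$, such that
$$|\zeta-\xi|<\delta\ \text{ for a root }\xi,\qquad|\xi'-\xi|\ge100\delta\ \text{ for all other roots }\xi'.\tag{3}$$
Every root has a record, and the records have total length $\tilde O(nt)$.

To remove duplicates, attach nine half-open dyadic squares of side $\delta$ to each record: the one containing $\zeta$ and its neighbours. They cover $\xi$ and lie within $4\delta$ of it. So records of different roots have disjoint squares, while two records of the same root have a nested pair of squares.

Discard a record if one of its squares lies strictly inside a square of another record, or equals a square of an earlier record. Exactly one record per root survives. If squares are encoded by their quadtree addresses, containment is the prefix relation. One lexicographic sort and one scan then perform this step in time $\tilde O(nt)$.

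By (3), the surviving discs $D(\zeta,\delta)$ are disjoint and isolating. If one meets the real axis, then $|\xi-\bar\xi|\le4\delta$, so $\xi$ is real. The converse is clear. ∎

## 7. Consequences

**Proof of Theorem 2.** Run Theorem 1 with $L=0$. Each nonzero root comes with a chart, a zero $z$ of $\varphi$ with $|\varphi'(z)|\ge\varepsilon^8$, and a point $w$ with $|w-z|\le\eta$, where initially $\eta=\varepsilon^{35}$.

A request with modulus $(x-w)^2$ and volume $O(\log(1/\eta))$ gives $\varphi(w)$ and $\varphi'(w)$ to error $\eta^2$. Since $\|\varphi''\|\le1$, a rounded Newton step has error $O(\eta^2/\varepsilon^8)\le\eta^{3/2}$.

Iterate until $\eta\le2^{-L_i-3t}$, which absorbs the change of coordinates. Batch the requests of all roots in each round. There are logarithmically many rounds, and the total volume is $\tilde O(nt+\sum L_i)$. Apply Proposition 3.2. ∎

**Proof of Corollary 3.** The first two claims are part of Theorem 1.

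For stability, write $f(\mathrm iy)=E_0(y)+\mathrm iE_1(y)$ with $E_0,E_1\in\mathbb Z[y]$, and let $E$ be the one of degree $n$. By the Hermite–Biehler theorem, $f$ is stable exactly when:

- its coefficients are nonzero and have one sign;
- $E_0E_1$ has $2n-1$ simple real roots $y_1<\dots<y_{2n-1}$;
- the roots of $E$ are $y_1,y_3,\dots,y_{2n-1}$.

Theorem 1 checks the second condition and isolates the roots of $E$. Use Theorem 2 to approximate the $j$-th root of $E$ to within the radius of the disc of $y_{2j-1}$. By (3), applied to $E_0E_1$, this decides whether the two are equal. The precisions sum to $\tilde O(n\tau)$. ∎

**Proof of Theorem 4.** Define $t$ with $L=0$. Let $g=a_n\prod(x-\xi)$, where the product is over the distinct roots. Then $g\in\mathbb Z[x]$ is square-free and $\operatorname{Mea}(g)\le2^t$. We first show, in the spirit of Mignotte [Mi], that
$$\log\|g\|=O(t+\sqrt{nt}\log n).\tag{4}$$

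If $t\ge n$, use $\|g\|\le2^n\operatorname{Mea}(g)$. Otherwise let $k=\lceil\sqrt{nt}\rceil\le n$. Choose $|w|=1$ with $|g(w)|=\|g\|$, and put $w_j=(1-j/(2nk))w$ for $1\le j\le k$. Then $|g(w_j)|\ge\|g\|/2$.

Mahler's inequality [Ma] states that $|\operatorname{disc}F|\le m^m\operatorname{Mea}(F)^{2m-2}$ for $F\in\mathbb C[x]$ of degree $m$. Apply it to $g\prod(x-w_j)$. Since $|\operatorname{disc}g|\ge1$,
$$(\|g\|/2)^{2k}(2n^2)^{-k^2}\le(2n)^{2n}2^{4nt}.$$
This proves (4).

The integer polynomial $u=gf'/f$ is a sum of $n$ polynomials $g/(x-\xi)$, so $\|u\|\le n^{O(1)}\|g\|$. Thus $g$ and $u$ have $B$-bit coefficients, for a known $B=\tilde O(t+\sqrt{nt})$.

Modulo a prime $q\nmid a_n$, the reduced denominator of $f'/f$ divides $g$. It has the same degree as $g$ if $q>n$ and $q\nmid\operatorname{disc}g$. Only $O(nt)$ primes divide $a_n\operatorname{disc}g$.

Choose $2B+4$ distinct random primes among the first $Cnt$ primes above $n$, and discard those dividing $a_n$. Reduce $f'/f$ to lowest terms modulo each, normalizing the denominator to have leading coefficient $a_n$. Keep the results with maximal denominator degree. Combine them by Chinese remaindering into $\tilde u,\tilde g$. This costs $\tilde O(nB)$, and for large $C$ it gives $(u,g)$ with probability at least $1/2$.

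Accept if $f'\tilde g=f\tilde u$, and otherwise repeat. An accepted $\tilde g$ vanishes at every root of $f$ and has degree at most $\deg g$, so it is proportional to $g$. Apply Theorem 1 to $\tilde g$. ∎

## Appendix. Proof of Lemma 2.2

We follow Schönhage's splitting-circle scheme and root counting [Sc]. The use of three centres is from Neff and Reif [NR], and inversion by root squaring is from [BFGM]. To locate a balanced splitting circle, we use rounded local polynomials and a discriminant bound in place of Pan's recursion on derivatives.

Increase $P$ by $O(M\log M)$. Given a monic polynomial of degree $2\le m\le M$ with zeros in $U$, we perturb it by at most $2^{-P}$ and split the result into two monic factors of degree at most $59m/60$. We compute both factors to error $2^{-P}$ in time $\tilde O(mP)$.

This suffices. The recursion has depth $O(\log M)$ and total error $O(M2^{M-P})$. By Rouché's theorem, each perturbation increases the root radius by at most $1/(8M)$, so all zeros stay in $U$. The final zeros can be rounded to the stated length.

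We use one elementary bound. If $\deg F\le m$, $|x|\le10$, and $x$ has distance at least $\delta\le1$ from every zero $z$ of $F$, then
$$|F(x)|\ge(\delta/12)^m\|F\|.\tag{5}$$
This holds because $|x-z|/(1+|z|)\ge\delta/12$.

**A. Approximate counting.** Let $\nu(a,r)$ be the number of zeros of $F$ in $D(a,r)$. Let $|a|\le2$ and $1/4\le r\le4$ have $O(\log m)$ bits, and let $m^{-O(1)}\le\delta\le1/8$. From $\tilde O(m)$ bits of relative precision of $F$, we can compute in time $\tilde O(m^2)$ an integer $j$ with
$$\nu(a,r-\delta)\le j\le\nu(a,r+\delta).$$

An affine substitution loses $O(m)$ bits and changes $\delta$ by a constant factor, so assume $a=0$ and $r=1$. Put $\eta=\delta/(100m^2)$.

For any $\rho\le1$, some circle with radius in $[\rho,\rho+\eta]$ has distance at least $\eta/(2m+2)$ from all zeros. Apply (5) and Rouché's theorem on this circle. After rounding to $O(m\log m)$ relative bits, $D(0,\rho+\eta)$ contains at least as many zeros as $D(0,\rho)$ did before.

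Perform $O(\log m)$ root-squaring steps $F_{i+1}(x^2)=F_i(x)F_i(-x)$, rescaling and rounding after each. Iterating $\rho\mapsto\rho^2+\eta$ shows that the last polynomial has at least $k=\nu(0,1-\delta)$ zeros of modulus at most $1/(10m^2)$. So it equals $Gh$ with $\|G-x^k\|\le1/(9m)$.

Its coefficients of index less than $k$ are then at most $\|Gh\|/(8m)$. Hence the index $j$ of a largest coefficient is at least $k$. The same argument for $x^mF(1/x)$ gives $j\le\nu(0,1+2\delta)$. Halving $\delta$ gives the claim.

**B. Excluding tiny clusters.** Take $P'=P+O(\log m)$. Round the non-leading coefficients of $2^{P'}F$ to multiples of $3$ in $\mathbb Z[\mathrm i]$, with constant term not divisible by $9$. By Eisenstein's criterion the result is square-free, so its discriminant has modulus at least $1$. From now on $F$ is the rounded polynomial.

Call a disc *heavy* if it contains $k>0.9m$ zeros. Its radius $\rho$ then satisfies $1\le2^{2mP'+m^2}\rho^{k(k-1)}$. Hence $\rho\ge2^{-O(P/m)}$.

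**C. Zooming.** The disc $U$ is heavy. Apply A with $r=3/8$ and $\delta=1/8$ at all $a\in\frac18\mathbb Z[\mathrm i]$ with $|a|\le2$.

If a count exceeds $0.9m$, then $D(a,1/2)$ is heavy. Replace $F(x)$ by $F(a+x/2)$ and repeat. Otherwise stop. At that point no disc of radius $1/8$ is heavy, since such a disc would meet $U$ and lie in some $D(a,1/4)$. By B, there are $O(P/m)$ steps.

Each substitution loses $O(m)$ bits of relative precision, so $\ell$ steps need only $\tilde O(m\ell)$ bits of $F$. To perform $\ell$ steps:

1. Perform the first $\ell/2$ recursively on a suitably rounded copy.
2. Apply their composite substitution by one Taylor shift.
3. Round again and perform the remaining steps recursively.

All counts are valid for the exact polynomial. The cost satisfies $T(\ell)\le2T(\ell/2)+\tilde O(m^2\ell)$, so the total is $\tilde O(mP)$.

**D. Finding a balanced circle.** Now $U$ is heavy and no disc of radius $1/8$ is. For $a\in\{2,-2,2\mathrm i\}$, let $r_a\in[1,3]$ be the $\lceil m/2\rceil$-th smallest distance from $a$ to a zero. We have
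$$8\operatorname{Re}z=|z+2|^2-|z-2|^2,\qquad8\operatorname{Im}z=|z+2|^2+|z-2|^2-2|z-2\mathrm i|^2.$$
So the points whose three distances are all within $1/100$ of the $r_a$ form a set of diameter less than $1/8$. At least $m/10$ zeros lie outside this set. Hence, for some $a$, we have $\nu(a,r)\in[m/60,59m/60]$ throughout an open interval of length $1/100$ with endpoint $r_a$.

Choose $k=O(\log m)$ with $2^k>m$, and put $\delta=2^{-11-k}$. Apply A at the three centres, with all radii in $[1/2,4]$ that are multiples of $2^{-9}$. For some centre, two consecutive counts lie in $[m/60,59m/60]$.

Divide the interval between these two radii into $2^k$ parts of length $4\delta$. The counts at the division points are nondecreasing. Bisect $k$ times, keeping the half with the smaller increase. This finds two adjacent points with equal counts. The circle midway between them has distance at least $\delta$ from all zeros, and it encloses between $m/60$ and $59m/60$ of them.

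**E. Splitting.** Map this circle to the unit circle. The power sums $s_1,\dots,s_m$ of the enclosed zeros are Laurent coefficients of $F'/F$ on that circle. They are determined by the Laurent coefficients of $1/F$ with indices in $[-2m,2m]$.

Let $F_0$ be $F$ rescaled, and let $F_{i+1}(x^2)=c_iF_i(x)F_i(-x)$. The scale factors are powers of two that keep the largest coefficient of order $1$. The identity
$$\frac1{F_i(x)}=\frac{c_iF_i(-x)}{F_{i+1}(x^2)}$$
gives the required coefficients of $1/F_i$ from those of $1/F_{i+1}$, in the same index range, by one multiplication.

By (5), $c_i$ and the values of $|F_i|^{\pm1}$ on the circle are at most $2^{O(m\log m)}$. Each step, forward or backward, therefore loses $O(m\log m)$ bits.

Work with a sufficiently large precision $P''=\tilde O(P)$. After $O(\log(mP''))$ steps, every zero has modulus below $2^{-P''}$ or above $2^{P''}$. The last iterate is then a monomial up to relative error $O(m2^{-P''})$, so its reciprocal is known. Working backward gives the power sums in time $\tilde O(mP)$.

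If $j$ zeros are enclosed, the reversal of their monic polynomial is
$$\exp\Big(-\sum_{l\le j}s_lx^l/l\Big)\bmod x^{j+1}.$$
Scale $x$ by a power of two near $1/(200m)$, at a cost of $O(m\log m)$ bits. Newton's iteration for the exponential then uses polylogarithmically many operations on series of polynomially bounded norm. Each operation loses $O(\log m)$ bits.

Finally, undo the affine substitutions and obtain the other factor by division (Lemma 2.1). The total cost is $\tilde O(mP)$. ∎
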